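\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{times,amsmath,amsthm,amssymb,enumitem,xspace,booktabs}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\val}{\mathrm{val}}
\newcommand{\vin}{\mathrm{in}}
\newcommand{\vout}{\mathrm{out}}
\newcommand{\stconn}{\textsc{stconn-dag}\xspace}
\newcommand{\acyc}{\textsc{acyc}\xspace}
\newcommand{\topo}{\textsc{topo-sort}\xspace}
\newcommand{\fas}{\textsc{fas}\xspace}
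\newcommand{\fassiz}{\textsc{fas-size}\xspace}
\newcommand{\nidx}{\textsc{nested-index}\xspace}
\newcommand{\pparagraph}[1]{\medskip\noindent{\bfseries #1.}~}

\title{Polynomial Pass Lower Bounds for Reachability\\ and Vertex Ordering in Directed Graph Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that deciding $s$--$t$ reachability, testing acyclicity, and sorting topologically in an $n$-vertex digraph stream each require either polynomially many passes or almost quadratic space. Precisely, for every $\eps>0$ there is a $\gamma>0$ such that $n^{\gamma}$ passes and $n^{2-\eps}$ bits of space do not suffice. This holds even if the edges arrive in uniformly random order and the algorithm need only succeed with probability $\frac12+n^{-\gamma}$. The same bound applies to any multiplicative approximation of the minimum feedback arc set and, in undirected graphs, to exact $s$--$t$ distance and bipartite perfect matching. Previously, even for adversarial order, almost quadratic space was known to be necessary only for $o(\sqrt{\log n})$ passes, and the best lower bound for semi-streaming algorithms was $\Omega(\log n/\log\log n)$ passes. For random order, the known $p$-pass space bound was $n^{1+\Omega(1/p)}$, and it required error probability $1/p^{\Omega(p)}$.
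\end{abstract}

\section{Introduction}\label{sec:intro}

Connectivity of an undirected graph can be decided in one pass over its edges, using $\tO(n)$ space.\footnote{The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$. Algorithms using $\tO(n)$ space are called \emph{semi-streaming}. Logarithms are to base $2$.} The corresponding questions for digraphs are whether $s$ can reach $t$, whether there is a cycle, and how to order the vertices if there is none. For these, every known algorithm that saves a polynomial factor over storing the graph makes polynomially many passes. The known lower bounds, however, leave room for a semi-streaming algorithm with $O(\log n)$ passes.

In this paper we prove that polynomially many passes are necessary, and that a random ordering of the stream does not change this.

\pparagraph{Previous Work}
Guruswami and Onak~\cite{GO16} proved that reachability requires $n^{1+\Omega(1/p)}/p^{O(1)}$ space in $p$ passes, so that semi-streaming algorithms need $\Omega(\log n/\log\log n)$ passes. Our starting point is the work of Chakrabarti, Ghosh, McGregor, and Vorotnikova~\cite{CGMV20}. They carried this bound over to acyclicity, topological sorting, and feedback arc set. Their main technical theorem extends it to randomly ordered streams, for algorithms with error probability $1/p^{\Omega(p)}$.

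For adversarial order, Assadi and Raz~\cite{AR20} raised the space bound to $n^{2-o(1)}$ for two passes, and Chen, Kol, Paramonov, Saxena, Song, and Yu~\cite{CKPSSY21} did so for $o(\sqrt{\log n})$ passes. Assadi and Sundaresan~\cite{AS23} obtained an $\Omega(\log n)$ pass bound for semi-streaming algorithms under an unproven hypothesis on Ruzsa--Szemer\'edi graphs. Polynomial pass bounds are known for some other problems, such as the lexicographically first maximal independent set~\cite{ACK19} and degeneracy~\cite{AGLMM24}.

On the algorithmic side, $n^{1/2+o(1)}$ semi-streaming passes suffice for reachability~\cite{AJJST22}, and for acyclicity and topological sorting~\cite{GJ26}. Hoppenworth, Li, Mahabadi, and Tarnawski~\cite{HLMT26} recently reduced this to $n^{1/3+o(1)}$. Both \cite{GJ26} and \cite{HLMT26} describe the gap between these bounds and $\Omega(\log n/\log\log n)$ as a long-standing open problem.

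\subsection{Results}

\begin{table}[!hbt]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c c c c c}
\toprule
{\bf Source} & {\bf Passes} & {\bf Input Order} & {\bf Space Bound} & {\bf Notes}\\
\midrule
\cite{GO16} & $p$ & adversarial & $n^{1+\Omega(1/p)}/p^{O(1)}$ & \\
\cite{CGMV20} & $p$ & random & $n^{1+\Omega(1/p)}/p^{O(1)}$ & error $1/p^{\Omega(p)}$\\
\cite{AR20} & $2$ & adversarial & $n^{2-o(1)}$ & \\
\cite{CKPSSY21} & $o(\sqrt{\log n})$ & adversarial & $n^{2-o(1)}$ & \\
Theorem~\ref{thm:main} & $n^{\gamma(\eps)}$ & random & $n^{2-\eps}$ & error $\frac12-n^{-\gamma(\eps)}$\\
\midrule
folklore, after \cite{UY91} & $p\le n$ & adversarial & $\tO(n^2/p)$ & upper bound\\
\cite{HLMT26} & $n^{1/3+o(1)}$ & adversarial & $\tO(n)$ & upper bound\\
\bottomrule
\end{tabular}
\caption{Lower bounds (top) and upper bounds (bottom) for $s$--$t$ reachability.}
\label{table:results}
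\end{table}

\pparagraph{Directed Graphs}
Our main result is the following. The problems are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there is a $\gamma=\Omega\big(\eps^4/\log^2(2/\eps)\big)$ such that the following holds for all sufficiently large $n$. No algorithm that uses at most $n^{2-\eps}$ bits of space and makes at most $n^{\gamma}$ passes over a randomly ordered stream solves \stconn with success probability at least $\frac12+n^{-\gamma}$. The same is true of \acyc, of \topo, and of every multiplicative approximation to \fas or \fassiz.
\end{theorem}

Thus $n^{o(1)}$ passes require $n^{2-o(1)}$ space. Together with the algorithms above, the theorem shows that the semi-streaming pass complexity of reachability, acyclicity, and topological sorting is $n^{\Theta(1)}$ under either ordering. Our exponent $\gamma$ is small, and we do not determine the optimal one. Table~\ref{table:results} compares the known bounds.

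\pparagraph{Undirected Graphs}
Standard reductions give the same lower bound for exact $s$--$t$ distance in unweighted undirected graphs and for bipartite perfect matching (Corollary~\ref{cor:undir}).

\pparagraph{Techniques}
In Section~\ref{sec:comm} we compose a variant of the index function, on a table of constant size $M$, with itself $c=\Theta(\log n)$ times. We show that evaluating the result with communication $M^{(1-\delta)c}$ takes $2^{\Omega(\delta^2c)}$ rounds. The core is a short potential argument about batches of queries. We transfer it to communication with the inner product gadget and density-restoring partitions. These tools come from the lifting theorems of~\cite{GLMWZ16,GPW20,CFKMP21}, the last of which preserves rounds. We prove the simple average-case version that we need.

In Section~\ref{sec:graph} we evaluate this function by reachability in a digraph with only about $M^{c/2}$ vertices. Three ingredients have precedents. We select one entry of a dense table by placing hard subinstances on both sides of it, as in~\cite{AR20,CKPSSY21}. The table entries are themselves smaller hard instances, as in~\cite{KN24,AKNS24,LNNS26}. Finally, convexity keeps overlapping paths from interfering, as in the constructions of Behrend~\cite{Beh46} and Hesse~\cite{Hes03}. Giving each level of the recursion its own coordinates for this last purpose would cost $2^{\Theta(c^2)}$ vertices. Our main new step is a self-similar embedding in which all levels share one space of constant dimension, so that each level costs only a constant factor.

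In Section~\ref{sec:stream} we handle random order through a random partition of the edges between two players, following~\cite{CCM16,CGMV20}. To survive the partition, each input bit is split into XOR shares, an idea that Assadi and Behnezhad~\cite{AB21} used for one-pass matching.

\subsection{Models and Preliminaries}\label{sec:prelim}

\pparagraph{Streams}
The input is a simple graph on a known set of at most $n$ vertices. In the random-order model, its edges are permuted uniformly at random, and every pass sees this same order. An algorithm must achieve its success probability on every valid input graph, where the probability is over the order and the algorithm's coins. Computation is unrestricted. A lower bound for random order also holds for adversarial order.

\pparagraph{Vertex Ordering Problems}
We use the problem names of~\cite{CGMV20}. Given an ordering of the vertices, a \emph{back edge} is an edge whose head precedes its tail.
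\begin{description}[font=\normalfont,topsep=2pt,itemsep=0pt,labelindent=\parindent]
\item[\stconn:] Given an acyclic digraph and specified vertices $s,t$, decide whether $s$ can reach $t$.
\item[\acyc:] Decide whether the digraph has a directed cycle.
\item[\topo:] Given an acyclic digraph, find an ordering with no back edges.
\item[\fas, \fassiz:] Find an ordering with the fewest back edges, or find that minimum number.
\end{description}
The minimum is zero exactly for acyclic digraphs. So, as observed in~\cite{CGMV20}, a multiplicative approximation to \fas solves \topo, and one to \fassiz solves \acyc.

\pparagraph{Communication Protocols}
In an \emph{$(R,S)$-protocol}, Alice and Bob alternately send a total of $R$ messages of $S\ge1$ bits each, starting with Alice. They may use public coins. The output is determined by the messages and the coins.

\section{The Nested Index Problem and its Hardness}\label{sec:comm}

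This section defines the communication problem behind our lower bounds and shows that it needs many rounds.

Fix positive integers $m,c,b$ and put $M=2^m$. Consider a tree with its root at level $c$ and its leaves at level $0$. Each internal node $u$ has $M+1$ children: a \emph{selector} $u_*$, and a \emph{table child} $u_\alpha$ for each $\alpha\in\bits^m$. Each leaf $w$ has a \emph{label} consisting of bits $z_{w,1},\ldots,z_{w,cm+1}$.

We define a set $A(u)$ of \emph{active} leaves below each node $u$, and write
\[
  \val_i(u)=\bigoplus_{w\in A(u)} z_{w,i}\,.
\]
For a leaf, $A(u)=\{u\}$. For a node at level $j\ge1$,
\[
  A(u)=A(u_*)\cup A(u_{\alpha(u)})\,,\quad\text{where}\quad
  \alpha(u)=\big(\val_{(j-1)m+1}(u_*),\ldots,\val_{jm}(u_*)\big)\,.
\]
We call $\alpha(u)$ the \emph{address} of $u$. By induction, $A(u)$ depends only on the first $jm$ label bits of the leaves below $u$. Also,
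\begin{equation}\label{eq:val}
  \val_i(u)=\val_i(u_*)\oplus\val_i(u_{\alpha(u)})\,.
\end{equation}

Let $N=(M+1)^c(cm+1)$ be the total number of label bits, and view the labels as a string $z\in\bits^N$. In the \nidx problem, Alice and Bob hold $X,Y\in(\bits^b)^N$, respectively. Each bit of $z$ is the inner product modulo $2$ of the corresponding coordinates of $X$ and $Y$. The goal is to output $f(z):=\val_{cm+1}(\mathrm{root})$.

\begin{theorem}\label{thm:comm}
Let $0<\eta\le\frac14$, $b\ge30$, and $RS\le M^{(1-4\eta)c}$. On uniformly random inputs, an $(R,S)$-protocol solves \nidx with probability at most
\[
  \tfrac12+R\exp(-2\eta^2c)+(R+1)\zeta\,,\qquad\text{where } \zeta=(1+2^{-0.4b})^N-1\,.
\]
\end{theorem}

\subsection{One Batch of Queries}

We first show that a batch of leaves, chosen with only partial knowledge of the labels, contains little of the active set. In this subsection, fix a set $I$ of leaves together with arbitrary labels for them. All other label bits are uniform and independent. Call a node $u$ \emph{settled} if $A(u)\subseteq I$.

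\begin{lemma}\label{lem:settled}
Whether $u$ is settled does not depend on the random labels. If $u$ is settled, then neither do $A(u)$ and the bits $\val_i(u)$. If $u$ is at level $j$ and is not settled, then the bits $\val_i(u)$ with $i>jm$ are uniform and independent.
\end{lemma}
\begin{proof}
The first two statements follow by induction on the level. Indeed, an internal node $u$ is settled exactly when $u_*$ is settled, which determines $\alpha(u)$, and $u_{\alpha(u)}$ is settled too. For the last statement, condition on the first $jm$ bits of every label. This fixes $A(u)$, which contains a leaf outside $I$. The remaining bits of that leaf are uniform and independent of everything else.
\end{proof}

For a leaf $w$ below $u$, let $\omega_u(w)$ be the product, along the tree path from $u$ to $w$, of a factor $\eta$ for each step to a selector and a factor $1-\eta$ for each step to a table child. Extend $\omega_u$ additively to sets. By induction, $\omega_u(A(u))=1$. Define $\theta\in(0,1]$ by
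\[
  M^{\theta}=\frac{1-\eta}{1-2\eta}\,.
\]

\begin{lemma}[Progress Lemma]\label{lem:progress}
Let $u$ be at level $j$, and let $J$ be a fixed set of leaves below $u$ that is disjoint from $I$. Then $\EE\,\omega_u(A(u)\cap J)\le(1-\eta)^j|J|^{\theta}$.
\end{lemma}
\begin{proof}
We use induction on $j$. The case $j=0$ holds because $|J|\in\bits$. For $j\ge1$, let $J_\alpha$ be the part of $J$ below $u_\alpha$.

If $u_*$ is settled, then $A(u_*)$ misses $J$ and $\alpha(u)$ is fixed. The expectation is then at most $(1-\eta)\cdot(1-\eta)^{j-1}|J_{\alpha(u)}|^\theta$, which suffices.

Otherwise $\alpha(u)$ is uniform, by Lemma~\ref{lem:settled}. It depends only on labels below $u_*$, so it is independent of the labels below the table children. By the induction hypothesis and concavity, the expectation is at most
\[
  (1-\eta)^{j-1}\Big(\eta|J|^\theta+\frac{1-\eta}{M}\sum_\alpha|J_\alpha|^\theta\Big)
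  \le(1-\eta)^{j-1}|J|^\theta\big(\eta+(1-\eta)M^{-\theta}\big)
  =(1-\eta)^j|J|^\theta\,.\qedhere
\]
\end{proof}

\subsection{From Queries to Messages}

For $F\subseteq[N]$, call a nonempty set $\cX\subseteq(\bits^b)^N$ \emph{dense outside $F$} if a uniform $X\in\cX$ satisfies $\Pr[X_U=x]\le2^{-0.9b|U|}$ for all $U\subseteq[N]\setminus F$ and all $x$.

We recall the density-restoring partition~\cite{GPW20} of an arbitrary set $\cX$ with respect to $F$. Start with $\cZ=\cX$. While $\cZ$ is nonempty, choose an inclusion-maximal $U\subseteq[N]\setminus F$, possibly empty, such that for some $x$ at least a $2^{-0.9b|U|}$ fraction of $\cZ$ satisfies $X_U=x$. Make these elements a part and remove them from $\cZ$. This part is constant on $U$ and, by maximality, dense outside $F\cup U$. If $P$ is the part containing a uniform element of $\cX$, and $U,\cZ$ are the sets from the step that created $P$, then
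\begin{equation}\label{eq:partition}
  \EE\log\frac{|\cX|}{|P|}\le 0.9b\,\EE|U|+\EE\log\frac{|\cX|}{|\cZ|}\le0.9b\,\EE|U|+2\,.
\end{equation}
The last inequality holds because $\EE\log(|\cX|/|\cZ|)$ is a lower Riemann sum for $\int_0^1\log(1/y)\,dy<2$.

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
By averaging, assume that the protocol is deterministic. We extend its messages so as to define sets $\varnothing=F_{-1}=F_0\subseteq F_1\subseteq\cdots\subseteq F_R\subseteq[N]$. The inputs consistent with the extended transcript always form a rectangle $\cX\times\cY$. In round $t$ the speaker, say Alice, does the following.
\begin{enumerate}[itemsep=0pt,topsep=3pt]
\item She sends her original message.
\item She announces the coordinates of $X$ in $F_{t-1}\setminus F_{t-2}$.
\item She forms the density-restoring partition of the current $\cX$ with respect to $F_{t-1}$, and announces the part containing $X$. If $U$ is the set belonging to that part, then $F_t=F_{t-1}\cup U$.
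\end{enumerate}
After round $t$, the speaker's side of the rectangle is constant on $F_t$, and both sides are dense outside $F_t$.

\begin{claim}\label{clm:size}
$\EE|F_R|\le RS$.
\end{claim}
\begin{proof}
Define Alice's deficiency as $b(N-|F|)-\log|\cX|$, where $F$ is the set of coordinates she has fixed in steps 2 and 3 so far. Define Bob's similarly. Both start at zero and are never negative. In expectation, step 1 increases the speaker's deficiency by at most $S$. Step 2 does not increase it in expectation, since each announced coordinate has entropy at most $b$. By~\eqref{eq:partition}, the expected change in step 3 is at most $2-0.1b\,\EE|F_t\setminus F_{t-1}|$. Summing over the rounds gives $0.1b\,\EE|F_R|\le R(S+2)\le3RS$.
\end{proof}

For $1\le t\le R+1$, let $V_t$ consist of the extended transcript of the first $t-1$ rounds together with the whole input of the player whose turn is next. The other player's input is fixed on $F_{t-1}$, so $V_t$ determines $z$ on $F_{t-1}$. For $t\le R$, it also determines $F_t$.

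\begin{claim}\label{clm:uniform}
On average over $V_t$, the conditional distribution of $z$ on $[N]\setminus F_{t-1}$ is within total variation distance $\zeta$ of uniform.
\end{claim}
\begin{proof}
Fix the transcript and suppose Alice is next. Then $X$ and $Y$ are independent, and each is uniform on a set that is dense outside $F_{t-1}$. Let $U\subseteq[N]\setminus F_{t-1}$ be nonempty. Given $X$, the parity of $z$ on $U$ has bias $B(X_U)$, where $B(x)=\EE_Y(-1)^{\ang{x,Y_U}}$. Density and Parseval's identity give
\[
  \EE\,B(X_U)^2\le2^{-0.9b|U|}\sum_xB(x)^2=2^{0.1b|U|}\sum_y\Pr[Y_U=y]^2\le2^{-0.8b|U|}\,.
\]
Hence $\EE|B(X_U)|\le2^{-0.4b|U|}$. The distance of a distribution from uniform is at most the sum of the absolute biases of its nonempty parities. Summing over $U$ proves the claim.
\end{proof}

Let $I_t$ be the set of leaves having a label bit in $F_t$. Write $A$ and $\omega$ for the active set and weight function of the root. Fix $t\le R$ and a value of $V_t$, and suppose for the moment that $z$ is exactly uniform outside $F_{t-1}$. After conditioning further on all labels in $I_{t-1}$, we can apply Lemma~\ref{lem:progress} with $I=I_{t-1}$ and $J=I_t\setminus I_{t-1}$. The quantity $\omega(A\cap J)$ lies in $[0,1]$, so by Claim~\ref{clm:uniform}, returning to the true distribution costs at most $\zeta$ on average. By concavity and Claim~\ref{clm:size},
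\[
  \EE\,\omega\big(A\cap(I_t\setminus I_{t-1})\big)\le(1-\eta)^c\,\EE\big[|I_t|^\theta\big]+\zeta\le(1-\eta)^c(RS)^\theta+\zeta\,.
\]
Since $RS\le M^{(1-4\eta)c}$ and $M^\theta=1+\eta/(1-2\eta)$,
\[
  (1-\eta)^c(RS)^\theta\le\exp\Big(-\eta c+\frac{\eta(1-4\eta)}{1-2\eta}\,c\Big)\le\exp(-2\eta^2c)\,.
\]
Summing over $t$ and using $\omega(A)=1$, we obtain
\[
  \Pr[A\subseteq I_R]\le\EE\,\omega(A\cap I_R)\le R\exp(-2\eta^2c)+R\zeta\,.
\]

Finally, $V_{R+1}$ determines the protocol's output. If $z$ were exactly uniform outside $F_R$ given $V_{R+1}$, then by Lemma~\ref{lem:settled}, $f(z)$ would be a uniform bit for every labeling of $I_R$ that leaves the root unsettled. By Claim~\ref{clm:uniform}, the probability that the output is correct and $A\not\subseteq I_R$ is therefore at most $\frac12+\zeta$. Adding the two bounds completes the proof.
\end{proof}

\section{A Small Digraph for Nested Index}\label{sec:graph}

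We now express \nidx as a reachability problem in which the number of vertices is roughly the square root of the number of leaves. Fix an integer $k\ge2$ and set
\begin{gather*}
  m=2k^2,\qquad r=2^k,\qquad T=6k^2+4,\qquad \xi=\frac1{5T},\qquad \nu=16kr,\\
  \beta=\nu/\xi=80Tkr,\qquad K=(T\beta)^{k+2},\qquad \ell=b(2b+1).
\end{gather*}
The point of these choices is that
\begin{equation}\label{eq:K}
  \log M=2k^2\,,\qquad\text{whereas}\qquad\log K=k^2+O(k\log k)\,.
\end{equation}
A digraph is \emph{layered} if its vertices are arranged in a sequence of layers and every edge goes from one layer to the next.

\begin{theorem}\label{thm:graph}
For every input to \nidx, the construction below gives a simple layered digraph on a fixed set of at most $16\,\ell^{k+2}K^c$ vertices. It has a vertex $\vin$ in its first layer and vertices $\vout_0,\vout_1$ in its last layer, and $\vout_d$ is reachable from $\vin$ if and only if $f(z)=d$.
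\end{theorem}

\subsection{The Construction}\label{sec:construction}

\pparagraph{Points and Motions}
A \emph{point} is a triple $(\tau,x,h)\in\RR\times\RR^k\times\RR$, whose entries are its \emph{time}, \emph{position}, and \emph{height}. We write $|x|$ for the Euclidean norm. For $v,a\in\ZZ^k$ and $e\in\ZZ$, define the \emph{motion}
\[
  g_{v,a,e}(\tau,x,h)=\big(\tau,\;x+a+\tau v,\;h+e+2\ang{v,x}+\tau|v|^2\big)\,.
\]
We call $v$ its \emph{velocity} and $(v,a)$ its \emph{signature}. Direct substitution gives
\[
  g_{v,a,e}\circ g_{v',a',e'}=g_{v+v',\;a+a',\;e+e'+2\ang{v,a'}}\,.
\]
So the motions form a group, and signatures add under composition.

Divide the time interval $[0,1]$ into $T$ equal \emph{slots}. For $q\in[T]$, the map
\[
  \Phi_q(\tau,x,h)=\Big(\frac{q-1+\tau}{T},\;\frac{x}{T\beta},\;\frac{h}{T\beta^2}\Big)
\]
shrinks an object of duration $1$ into slot $q$. Note that $\Phi_q(1,x,h)=\Phi_{q+1}(0,x,h)$.

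A \emph{vertex} is a point together with a \emph{tag} in $\bits^3$. We abbreviate the tag $(d,0,0)$ to $d$. Maps on points act on vertices and graphs, leaving tags unchanged. In a union of graphs, \emph{vertices with the same point and the same tag are identified}. This is how we save vertices.

For each node $u$ and index $i$, we build a \emph{gadget for $(u,i)$}, whose purpose is to compute $\val_i(u)$. Its \emph{level} is the level of $u$. Its \emph{entry} is $\vin=((0,0,0),0)$ and its \emph{exits} are $\vout_d=((1,0,0),d)$ for $d\in\bits$. The digraph of Theorem~\ref{thm:graph} is a gadget for $(\mathrm{root},cm+1)$.

\pparagraph{Leaf Gadgets}
Let $u$ be a leaf, so that $z_{u,i}$ is the inner product of $b$ bits of Alice with $b$ bits of Bob. Write each of these $2b$ bits as the XOR of a \emph{group} of $b$ bits, called \emph{shares}. The shares can be chosen in any way, separately for every copy of a leaf gadget in the construction.

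The gadget has all eight tags at each of the points $(0,0,0),(1/\ell,0,0),\ldots,(1,0,0)$. Each of its $\ell$ steps consists of eight edges, which apply a function to the tag $(d,d',d'')$. For each of the $b$ terms of the inner product, we use $2b+1$ steps:
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item $b$ steps, each XORing one share of Alice's bit into $d'$;
\item $b$ steps, each XORing one share of Bob's bit into $d''$;
\item one step mapping $(d,d',d'')$ to $(d\oplus d'd'',0,0)$.
\end{itemize}
The unique maximal path from the entry ends at the exit with tag $z_{u,i}$.

\pparagraph{A Program for Internal Nodes}
Let $u$ be an internal node. View an address as a pair $(y,y')$ of vectors in $\{0,\ldots,r-1\}^k$; each vector takes $k^2$ bits. Write $\alpha(u)=(y,y')$. The gadget imitates the following program, in which a \emph{selector call} reads one bit of the form $\val_{i'}(u_*)$.
\begin{enumerate}[itemsep=1pt,topsep=3pt]
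\item Make $2k^2$ selector calls to read $y_1,y'_1,y_2,y'_2,\ldots,y_k,y'_k$. Remember only the bits of $y$ read so far, the bits of the current coordinate of $y'$, and the sum of the squared differences of the completed coordinates. This yields $y$ and $\rho=|y'-y|^2$.
\item Make a \emph{table call}. It starts from $(y,\rho)$ and replaces the memory by a pair $(\hat y,d)\in\{0,\ldots,r-1\}^k\times\bits$. The intended result is $\hat y=y'$ and $d=\val_i(u_{\alpha(u)})$, but the graph will allow other results.
\item Make $k^2$ selector calls to read $y'$ again. Abort if any bit disagrees with $\hat y$.
\item Make one selector call to read $\val_i(u_*)$, and output $d\oplus\val_i(u_*)$.
\end{enumerate}
There are $3k^2+2=T/2$ calls. At any given selector call, the number of possible memory states is at most $r^k\cdot r\cdot kr^2\le r^{k+4}=(16r)^k$. Assign these states distinct \emph{stations} in $\{0,\ldots,16r-1\}^k$. The only state at the first call gets station $0$.

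\pparagraph{Internal Gadgets}
The odd slots carry out the calls, in order, and each even slot updates the memory after the preceding call. We describe the contents of slot $q$ in \emph{slot coordinates}, in which time runs from $0$ to $1$. The gadget is the union over $q$ of the images of these contents under $\Phi_q$.

An odd slot is a union of \emph{pieces}. Each piece is a gadget for a child of $u$, moved by a motion.
\begin{itemize}[itemsep=1pt,topsep=3pt]
\item For a selector call reading $\val_{i'}(u_*)$, and for each station $\sigma$ of that call, take a gadget for $(u_*,i')$ moved by $g_{0,\sigma,0}$. Its entry is at $(0,\sigma,0)$ and its exits are at $(1,\sigma,0)$.
\item For the table call, and for \emph{every} address $(y,y')$, take a gadget for $(u_{(y,y')},i)$ moved by $g_{y'-y,\;y,\;-|y'-y|^2}$. Its entry is at $(0,y,-|y'-y|^2)$ and its exits are at $(1,y',0)$.
\end{itemize}

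An even slot consists of single edges that span the whole slot. We call them the \emph{links} of the gadget.
\begin{itemize}[itemsep=1pt,topsep=3pt]
\item After a selector call, for each station $\sigma$ and each answer $d$ on which the program does not abort, there is a link with tail $((0,\sigma,0),d)$. Its head is $((1,\sigma',0),0)$, where $\sigma'$ is the station of the next state, with two exceptions. At the end of stage 1, the head is $((1,y,-\rho),0)$ for the computed values $y,\rho$. At the end of stage 4, it is the point $(1,0,0)$ tagged with the output.
\item After the table call, for each pair $(\hat y,d)$ there is a link from $((0,\hat y,0),d)$ to $((1,\sigma',0),0)$, where $\sigma'$ is the station of $(\hat y,d)$.
\end{itemize}
Observe that every link has its tail at height $0$. Also, the input affects the construction only through the shares in the leaf gadgets, and it does not affect the vertex set.

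\subsection{Size Analysis}

For an edge, let $\Delta\tau,\Delta x,\Delta h$ denote the changes in the three coordinates from its tail to its head.

\begin{lemma}\label{lem:flat}
Gadgets of level $j$ have the following properties.
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=3pt]
\item They all use the same set of times in $[0,1]$, and every edge goes from one of these times to the next.
\item Every vertex has $|x|,|h|\le\xi$, and every edge has $|\Delta x|,|\Delta h|\le\xi\,\Delta\tau$.
\item Every vertex lies at a point of $\Lambda_j:=\frac{1}{\ell T^j}\big(\ZZ\times\beta^{-j}\ZZ^k\times\beta^{-2j}\ZZ\big)$.
\end{enumerate}
Consequently, a gadget of level $j$ has at most $16\,\ell^{k+2}K^j$ vertices.
\end{lemma}
\begin{proof}
All three properties are clear for $j=0$, and we proceed by induction. Property (a) holds because all internal gadgets have the same pattern of slots.

For (b), work in slot coordinates. The motion $g_{v,a,e}$ of any piece satisfies $|v|\le r\sqrt k$, $e=-|v|^2$, and $|a+\tau v|\le16r\sqrt k$ for $\tau\in[0,1]$. So the vertices of the piece have $|x|\le16r\sqrt k+1\le\nu$ and $|h|\le(|v|+1)^2\le\nu^2$. Its edges have $|\Delta x|\le(|v|+1)\Delta\tau\le\nu\Delta\tau$ and $|\Delta h|\le(|v|+1)^2\Delta\tau\le\nu^2\Delta\tau$. Links obey the same bounds in terms of $\nu$, since they have $\Delta\tau=1$, positions in $\{0,\ldots,16r-1\}^k$, and heights in $[-kr^2,0]$. Applying $\Phi_q$ gives (b), because $\nu/\beta=\xi$.

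For (c), motions preserve $\Lambda_{j-1}$, links have integer endpoints in slot coordinates, and $\Phi_q$ maps $\Lambda_{j-1}$ into $\Lambda_j$.

By (b) and (c), there are at most $2\ell T^j$ times, $(\ell T^j\beta^j)^k$ positions, $\ell T^j\beta^{2j}$ heights, and $8$ tags. The product of these numbers is $16\,\ell^{k+2}K^j$.
\end{proof}

\subsection{Correctness}

A path can pass from one piece to another wherever the two share a vertex. To control this, we analyze a gadget together with all the gadgets that may overlap it. A \emph{level-$j$ family} is a finite collection of pairs $(g,G)$, where each $G$ is a gadget of level $j$ and the motions $g$ have pairwise distinct signatures. Its \emph{union} is $\bigcup g(G)$. For example, the pieces in one odd slot of a gadget form a family.

\begin{lemma}\label{lem:family}
Different members of a family contribute no common edge to its union. Moreover, if the family has level $j\ge1$ and $q$ is odd, then the edges of its union in slot $q$ are the image under $\Phi_q$ of the edges of the union of a level-$(j-1)$ family. If $(\mathrm{id},G)$ belongs to the first family, then the pieces of $G$ in slot $q$ belong to the second.
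\end{lemma}
\begin{proof}
By Lemma~\ref{lem:flat}(b), an edge from a member with signature $(v,a)$ has $|\Delta x/\Delta\tau-v|\le\xi$, and its tail has $|x-a-\tau v|\le\xi$. Since $\xi<\frac12$, the edge determines $v$ and then $a$.

For a motion $g=g_{v,a,e}$, substitution shows that $g\circ\Phi_q=\Phi_q\circ g^*$, where
\[
  g^*=g_{\beta v,\;\;\beta(Ta+(q-1)v),\;\;\beta^2(Te+(q-1)|v|^2)}\,.
\]
Take the pairs $(g^*\circ g',G')$, where $(g,G)$ ranges over the given family and $(g',G')$ over the pieces of $G$ in slot $q$. Their union has the required edges, and $g^*=\mathrm{id}$ when $g=\mathrm{id}$. It remains to check that their signatures are distinct. The signature of $g^*$ is divisible by $\beta$ and determines that of $g$. The entries of the signature of $g'$ are smaller than $16r<\beta/2$ in absolute value. Hence the sum of the two signatures determines both $(g,G)$ and $(g',G')$.
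\end{proof}

The next lemma is the heart of the construction. The idea is that a wrong velocity makes a path gain height in proportion to the time spent at that velocity. A link lasts so long that the gain from one wrong link cannot be undone.

\begin{lemma}[Rigidity Lemma]\label{lem:rigid}
Let $(g,G)$ be a member of a family, where $G$ is a gadget for $(u,i)$. Suppose that a path in the union of the family leads from $g(\vin)$ to a vertex $w$ at time $1$, and that $g^{-1}(w)$ has height at most $0$. Then $w=g(\vout_{d})$ for $d=\val_i(u)$.
\end{lemma}
\begin{proof}
We use induction on the level $j$. Applying $g^{-1}$ to all members keeps their signatures distinct, so we may assume that $g=\mathrm{id}$.

Consider an edge of the path, contributed by a member with velocity $v$. Either $v=0$ or $|v|\ge1$, so Lemma~\ref{lem:flat}(b) gives
\[
  |\Delta x|\le(|v|+\xi)\Delta\tau\,,\qquad
  \Delta h\ge\big(|v|^2-2\xi|v|-\xi\big)\Delta\tau\ge\big(\tfrac12|v|-\xi\big)\Delta\tau\,.
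\]
Along the path, $\sum\Delta\tau=1$ and $\sum\Delta h\le0$. Therefore
\begin{equation}\label{eq:budget}
  \sum_{\text{edges of the path}}|v|\,\Delta\tau\le2\xi\,,
\end{equation}
and so $|x|\le3\xi$ throughout the path. If an edge of the path comes from a member with signature $(0,a)$, then the position of its tail is within $\xi$ of $a$. This gives $|a|\le4\xi<1$, so $a=0$. In other words, \emph{every edge of the path with $v=0$ belongs to $G$}.

If $j=0$, then every edge has $\Delta h=|v|^2\Delta\tau$ exactly. So all edges of the path have $v=0$. The path stays in $G$ and ends at the correct exit.

Now let $j\ge1$. The path crosses each even slot by a link of some member. Such an edge has $\Delta\tau=1/T>2\xi$, so~\eqref{eq:budget} forces $v=0$. Hence the path crosses every even slot by a link of $G$. In each odd slot, we pass to slot coordinates and use the level-$(j-1)$ family given by Lemma~\ref{lem:family}.

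Consider the slot of a selector call. The path begins this slot at the entry of $G$ or at the head of a link of $G$. That vertex is the entry of the piece of $G$ at some station $\sigma$. The path ends the slot at the tail of a link of $G$, and so at height $0$. The motion $g_{0,\sigma,0}$ preserves heights, so the induction hypothesis applies to this piece. It shows that the path ends the slot at position $\sigma$, tagged with the correct answer. Only one link of $G$ has that tail. Thus the path follows the program faithfully through every selector call.

In particular, the path begins the table slot at $((0,y,-\rho),0)$, where $(y,y')=\alpha(u)$ and $\rho=|y'-y|^2$. It ends that slot at the tail of a link of $G$, say at $((1,\hat y,0),d')$. It then passes through stage 3 without aborting, so $\hat y=y'$. Let $g'=g_{y'-y,\,y,\,-\rho}$ be the motion of the piece for $u_{\alpha(u)}$. We have shown that the path begins the table slot at $g'(\vin)$ and ends it at the point $(1,y',0)=g'(1,0,0)$. The induction hypothesis for this piece gives $d'=\val_i(u_{\alpha(u)})$.

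The last link therefore leads to the exit with tag $d'\oplus\val_i(u_*)$, which equals $\val_i(u)$ by~\eqref{eq:val}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Lemma~\ref{lem:flat} gives the layering and the bound on the number of vertices. No edge is created twice: the edges of a leaf gadget have distinct tails, so do the links of an internal gadget, and different pieces in a slot share no edge by Lemma~\ref{lem:family}. So the digraph is simple, by induction.

Also by induction, a gadget for $(u,i)$ has a path from its entry to the exit with tag $\val_i(u)$. To find it, follow the program, using the piece for $u_{\alpha(u)}$ in the table slot. Lemma~\ref{lem:rigid}, applied to a family with one member, shows that the other exit is unreachable.
\end{proof}

\section{Lower Bounds for Randomly Ordered Streams}\label{sec:stream}

It remains for Alice and Bob to present our digraph to a streaming algorithm in random order. We use only the following features of the construction.
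\begin{itemize}[itemsep=0pt,topsep=3pt]
\item The graph is simple, it has a fixed set of at most $n$ vertices, and its edges are indexed by a fixed set of names.
\item Each edge is either fixed or determined by a single share, and each share controls eight edges.
\item The shares are partitioned into groups of size $b$. Each group must XOR to a bit known to one player, its \emph{owner}, and is otherwise unconstrained.
\end{itemize}
Call such a graph a \emph{shared graph}.

\begin{lemma}\label{lem:random}
Suppose that, for all inputs and all valid choices of shares, any correct answer to a graph problem on a shared graph $H$ reveals $f(z)$ by a fixed rule. If a $p$-pass, $S$-space algorithm solves that problem on randomly ordered streams with success probability $\pi$, then a $(2p,S)$-protocol solves \nidx with probability at least $\pi-n^2(1-2^{-8})^b$.
\end{lemma}
\begin{proof}
Using public coins, give each edge name an independent uniform priority in $[0,1]$. Names with priority at most $\frac12$ go to Alice, and the others go to Bob. In each group, \emph{designate} the first share whose eight edges all go to the owner of the group. If there is none, designate the first share and say that the group \emph{fails}. There are at most $n^2$ groups, so some group fails with probability at most $n^2(1-2^{-8})^b$.

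Set all undesignated shares to independent public random bits. Set each designated share so that its group has the required XOR. Given the inputs and the priorities, the shares are then uniformly distributed subject to these XOR constraints. So, for fixed inputs, $H$ is independent of the priorities. Listing its edges by priority gives a uniformly random order, on which the algorithm succeeds with probability at least $\pi$.

If no group fails, each player knows all of the edges assigned to that player. Alice's edges form a prefix of the stream and Bob's form the rest. They simulate the algorithm by exchanging its memory $2p-1$ times, and Bob then announces the answer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\eta=\eps/25$. By~\eqref{eq:K}, we can choose $k=O(\eps^{-1}\log(2/\eps))$ so that $\log K\le(1+\eta)k^2$. Then $M\ge K^{2(1-\eta)}$. Set
\[
  \gamma=\frac{\eta^2}{3k^2}=\Omega\Big(\frac{\eps^4}{\log^2(2/\eps)}\Big)\,,\qquad b=\lceil\log^2n\rceil\,,
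\]
and let $c$ be the largest integer with $32\,\ell^{k+2}K^c\le n$. Since $k$ is a constant and $\ell=O(\log^4n)$, we have $K^c=n^{1-o(1)}$. For large $n$, it follows that $c\ge(\log n)/(2k^2)$ and $N\le K^{2c}(cm+1)\le n^3$.

Let $G$ be the digraph of Theorem~\ref{thm:graph}. It has at most $n/2$ vertices. For each problem we give a shared graph on which the answer reveals $f(z)$. The last two reductions follow ones in~\cite{CGMV20}.
\begin{itemize}[itemsep=1pt,topsep=3pt]
\item For \stconn, use $G$ with $s=\vin$ and $t=\vout_1$.
\item For \acyc and \fassiz, add the edge $(\vout_1,\vin)$ to $G$. This creates a cycle exactly when $f(z)=1$.
\item For \topo and \fas, take $G$ and a vertex-disjoint copy $G'$ with its own shares. Add the edges $(\vout_1,\vin')$ and $(\vout'_0,\vin)$. A cycle would have to use both of them, which would require both $f(z)=1$ and $f(z)=0$. So the graph is acyclic. In every topological ordering, $\vin$ precedes $\vin'$ if $f(z)=1$ and follows it if $f(z)=0$.
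\end{itemize}

Consider an algorithm with $p\le n^\gamma$ passes, space $S\le n^{2-\eps}$, and success probability $\pi$. Since $\gamma<\eps/2$, for large $n$ we have
\[
  M^{(1-4\eta)c}\ge K^{2(1-5\eta)c}=n^{2-0.4\eps-o(1)}\ge2pS\,.
\]
So Theorem~\ref{thm:comm} applies to the protocol of Lemma~\ref{lem:random}. We have $\exp(-2\eta^2c)\le n^{-3\gamma}$. By the choice of $b$, both $\zeta$ and $n^2(1-2^{-8})^b$ are $n^{-\omega(1)}$. Therefore
\[
  \pi\le\tfrac12+2n^{-2\gamma}+n^{-\omega(1)}<\tfrac12+n^{-\gamma}\,.\qedhere
\]
\end{proof}

As in~\cite{GO16,CGMV20}, the bound passes to two problems on undirected graphs.

\begin{corollary}\label{cor:undir}
The lower bound of Theorem~\ref{thm:main} also holds for each of the following problems on a randomly ordered stream of unweighted undirected edges:
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item computing the distance between two specified vertices;
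\item deciding whether a bipartite graph has a perfect matching.
\end{itemize}
\end{corollary}
\begin{proof}
Take $G$, $s=\vin$, and $t=\vout_1$ as above, and let $L+1$ be the number of layers. If we forget the edge directions, then $s$ and $t$ are at distance $L$ exactly when $G$ has a directed $s$--$t$ path.

For matching, create a left copy $w^+$ of every vertex $w\ne t$ and a right copy $w^-$ of every vertex $w\ne s$. Include the edge $\{u^+,w^-\}$ for each edge $(u,w)$ of $G$, and the fixed edge $\{w^+,w^-\}$ for each $w\ne s,t$. The fixed edges form a matching that misses only $s^+$ and $t^-$, and its augmenting paths correspond to the $s$--$t$ paths of $G$. So a perfect matching exists exactly when $f(z)=1$.

Both graphs are shared graphs on at most $n$ vertices, so the preceding proof applies.
\end{proof}

\pparagraph{Limits of the Lower Bound}
The exponent $\gamma$ must tend to zero with $\eps$. Indeed, the sampling method of Ullman and Yannakakis~\cite{UY91} solves reachability with $p\le n$ passes and $\tO(n^2/p)$ space. It runs $p$ steps of breadth-first search from $s$ and from each of $\tO(n/p)$ random vertices, and combines the results in memory. Together with Theorem~\ref{thm:main}, this shows that reachability can be decided in $n^{2-\Omega(1)}$ space if and only if $n^{\Omega(1)}$ passes are allowed.

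Chakrabarti et al.~\cite{CGMV20} also showed that a randomly ordered stream allows an $s$--$t$ path of length at most $2p+2$ to be detected with $p$ passes, $\tO(n)$ space, and error $2/p!$. This is why their lower bound needs a small error probability. That barrier does not apply to our instances, whose $s$--$t$ paths are much longer than the number of passes.

\end{document}
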